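\documentclass[a4paper,fleqn]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\swapnumbers
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\DD}{\,\mathrm d}
\newcommand{\Step}[1]{\medskip\noindent{\it Step #1.}}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{flushleft}
{\Large\bf Positive and negative eigenvalues of canonical systems\\[1ex] and the threshold of order one half}\\[5mm]
{\small\textbf{Abstract.}
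We determine the $n$-th positive and the $n$-th negative eigenvalue of an arbitrary two-dimensional canonical system up to a universal factor. The formula is explicit in the entries of the Hamiltonian and requires neither regularity nor monotonicity. A special case is a criterion of Kac--Krein type for Hardy's inequality with a weight of arbitrary sign.\\[1ex]
We also solve the inverse problem at this level of precision. Two explicit inequalities characterise the pairs of sequences that are, up to bounded factors, the positive and negative spectrum of a system in limit circle case. They describe how growth faster than the square root ties the two halves of the spectrum to each other.}
\end{flushleft}

\section{Introduction}

This paper is about the spectrum of the canonical system
\begin{equation}\label{sys}
y'(t)=zJH(t)y(t),\quad t\in(0,L),\qquad
J=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\quad
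H=\begin{pmatrix}h_1&h_3\\h_3&h_2\end{pmatrix}.
\end{equation}
Here $0<L\le\infty$, and $H$ is real and measurable with $H\ge0$ and $\tr H=1$. We impose $y_1(0)=0$, and in the limit circle case $L<\infty$ also $y_2(L)=0$. In the latter case the spectrum is the zero set of the entry $w_{22}$ of the monodromy matrix. Nevanlinna matrices of indeterminate moment problems are covered by this setting. They correspond to Hamburger Hamiltonians, which equal $\xi_{\phi_j}\xi_{\phi_j}^\top$, $\xi_\phi:=(\cos\phi,\sin\phi)^\top$, on consecutive intervals of lengths $l_j$, cf.\ \cite{Kac99}.

Much is known about the density of the \emph{moduli} of the eigenvalues; see \cite{Rom17,RW20,PRW23} and the survey \cite{RW25}. The most general result is due to Langer, Reiffenstein and Woracek \cite{LRW24}. They determine a Stieltjes transform of the counting function of the moduli up to universal constants, and give an algorithm that evaluates it up to a logarithmic factor. For Hamburger Hamiltonians with regularly varying data, Reiffenstein \cite{Rei25} found that the direction in which the angles $\phi_j$ move affects the growth once the order exceeds one half, while it has no effect for smaller orders. This observation is our starting point. It raises two questions.
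\begin{itemize}
\item[$\rhd$] How does the motion of $H$ determine the positive and the negative eigenvalues, taken separately?
\item[$\rhd$] Which distributions of positive and negative eigenvalues can occur, and what is the role of order one half?
\end{itemize}

The estimates just mentioned are invariant under $h_3\mapsto-h_3$, which reflects the spectrum, so they cannot answer the first question. Remling and Scarbrough \cite{RS20b} point out that comparison with the diagonal part of $H$ also fails for one half of the spectrum. Explicit one-sided estimates are known for strings and semibounded systems \cite{KK58,RS20a}.

As for the second question, Krein \cite{Kre52} characterised the entries of monodromy matrices by a condition on the derivative of the entire function at its zeros. That condition is sensitive to small displacements of the zeros, and it does not reveal which densities are possible. Systems of prescribed regular growth are constructed in \cite{BW06,LRW24}.

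We answer both questions, up to bounded factors and without regularity assumptions. Theorem~\ref{T1} in Subsection~\ref{SS11} gives the formula for the eigenvalues and is proved in Section~\ref{S2}. Theorem~\ref{T2} in Subsection~\ref{SS12} describes all limit circle spectra and is proved in Section~\ref{S3}.

\subsection*{Auxiliary notions}

\begin{enumerate}
\item Let $n_+(r)$ and $n_-(r)$ be the dimensions of the spectral subspaces of \eqref{sys} for $(0,r)$ and $(-r,0)$, and set
\[
\lambda_n^\pm:=\inf\{r>0: n_\pm(r)\ge n\}\in[0,\infty].
\]
If the spectrum is discrete, the finite numbers among $\lambda_n^+$ and $-\lambda_n^-$ are the positive and the negative eigenvalues.

\item If $L<\infty$, we continue $H$ to $(0,\infty)$ by the constant $\xi_{\pi/2}\xi_{\pi/2}^\top$. This encodes the boundary condition at $L$.

\item We use the data
\[
\mathrm d\sigma:=h_2\DD t,\qquad Q:=\frac{h_3}{h_2},\qquad \upsilon:=h_1-h_2Q^2\ge0,
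\]
where $Q:=0$ if $h_2=0$. Up to a change of variable and sign conventions, these are the coefficients of a generalised indefinite string in the sense of \cite{EK16}. If $H=\xi_\phi\xi_\phi^\top$ and $\sin\phi\neq0$, then $h_2=\sin^2\phi$, $Q=\cot\phi$ and $\upsilon=0$.

\item The notation $f\lesssim g$ means $f\le Cg$ with a constant $C$, and $f\asymp g$ means $f\lesssim g\lesssim f$.
\end{enumerate}

\subsection{Main results in terms of the Hamiltonian}\label{SS11}

We attach two kinds of quantities to an interval $I$. In the following suprema, $t<t'$ run through $I$, $c$ through $\R$, and $\eta$ through $(0,\infty)$. All sets are subsets of $I$. The numbers
\[
A_\pm(I):=\sup\ \eta\cdot\min\Big\{\sigma\{s<t:\pm Q(s)\le c\},\ \sigma\{s>t:\pm Q(s)\ge c+\eta\}\Big\}
\]
measure the ascents and the descents of $Q$. The number
\begin{align*}
S(I):=\sup\ \min\Big\{&\eta\,\sigma\{s<t:|Q(s)-c|\le\eta\},\ \ \eta\,\sigma\{s>t':|Q(s)-c|\le\eta\},\\
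&\frac1\eta\int_t^{t'}\Big(\upsilon+h_2\,(Q-c)^2\,\mathbf 1_{\{|Q-c|\ge8\eta\}}\Big)\DD s\Big\}
\end{align*}
measures excursions that leave a level and return to it. Set
\[
B_\pm(I):=\max\{A_\pm(I),S(I)\},\qquad
\Lambda_n^\pm:=\sup\ \min_{1\le j\le n}B_\pm(I_j),
\]
where the last supremum is over all families of $n$ disjoint bounded intervals $I_j\subseteq(0,\infty)$.

\begin{theorem}\label{T1}
For every Hamiltonian, every $n\ge1$ and both signs,
\[
\frac1{15}\,\Lambda_n^\pm\ \le\ \frac1{\lambda_n^\pm}\ \le\ 250\,000\,\Lambda_n^\pm .
\]
\end{theorem}

Discreteness of the spectrum is not assumed, and the index $n$ is the same on both sides. We have not optimised the constants.

The case $n=1$ settles a question about Hardy's inequality $\int u^2\DD Q\le C\int p\,u'^2$. For nondecreasing $Q$, the best constant is described by the criterion of Kac and Krein \cite{KK58} and Muckenhoupt \cite{Muc72}. Maz'ya and Verbitsky \cite{MV02} treated weights of arbitrary sign with an absolute value on the left-hand side. Without the absolute value, the general criteria known to us ask for a solution of a Riccati inequality; see \cite{MV19}.

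\begin{corollary}\label{C1}
Let $p>0$ and $Q$ be real measurable functions on an open interval $I$, with $1/p$ and $Q^2/p$ locally integrable. Let $C\in[0,\infty]$ be the least constant such that
\[
\langle Q',u^2\rangle:=-2\int_I Q\,uu'\DD t\le C\int_I p\,u'^2\DD t
\]
for all real, absolutely continuous, compactly supported $u$ with $\int p\,u'^2<\infty$. Then, with $h_2:=1/p$ and $\upsilon:=0$,
\[
\tfrac1{15}B_+(I)\le C\le250\,000\,B_+(I).
\]
\end{corollary}

Neither part of $B_+$ can be dropped. Take $p=1$ and $I=(-1,1)$. For $Q=\mathbf 1_{(0,1)}$ we have $A_+=1$ and $S=0$. For $Q=\mathbf 1_{(0,\varepsilon)}$ with small $\varepsilon$ we have $A_+=\varepsilon$ and $S\asymp\sqrt\varepsilon$.

\subsection{Main results in terms of the spectrum}\label{SS12}

Let $(\mu_j^+)$ and $(\mu_j^-)$ be nondecreasing sequences of positive numbers. Each of them may be empty, finite, or infinite and unbounded. In this context we write
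\[
n_\pm(r):=\#\{j:\mu_j^\pm<r\},\qquad n:=n_++n_-,\qquad N(r):=1+\int_0^r\frac{n(t)}t\DD t .
\]

\begin{theorem}\label{T2}
The following statements are equivalent.
\begin{enumerate}[label={\rm(\roman*)}]
\item There is a Hamiltonian in limit circle case that has as many positive and negative eigenvalues as $(\mu_j^+)$ and $(\mu_j^-)$ have terms, with $\lambda_j^+\asymp\mu_j^+$ and $\lambda_j^-\asymp\mu_j^-$.
\item There is $K\ge1$ such that, for all $1\le a\le r$ and both signs,
\begin{align}
\frac{N(r)}r&\le K\,\frac{N(a)}a,\label{lin}\\
\frac{N(r)}{\sqrt r}&\le K\bigg(\frac{N(a)}{\sqrt a}+\int_a^r\frac{n_\pm(t)}{t^{3/2}}\DD t\bigg).\label{half}
\end{align}
\end{enumerate}
\end{theorem}

The main part is the implication (ii)$\Rightarrow$(i). Condition \eqref{half} says that any growth of $N$ beyond the square root, over any range of scales, must be supported by eigenvalues of \emph{each} sign. Together with the linear bound \eqref{lin}, this is the only restriction.

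\begin{corollary}\label{C2}
Let $\rho_+$ and $\rho_-$ denote the convergence exponents of the positive and of the negative eigenvalues.
\begin{enumerate}[label={\rm(\roman*)}]
\item A pair $(\rho_+,\rho_-)$ of nonnegative numbers occurs in limit circle case if and only if $\max\{\rho_+,\rho_-\}\le\frac12$ or $\rho_+=\rho_-\le1$.
\item Suppose that limit circle case holds and $n(r)\asymp g(r)$ for large $r$, where $g$ is regularly varying with index larger than $\frac12$. Then $n_+(r)\asymp n_-(r)\asymp g(r)$ for large $r$.
\end{enumerate}
\end{corollary}

\begin{remark}
The restriction on the exponents in Corollary~\ref{C2}\,(i) is a phenomenon of classical $\cos\pi\rho$ type, and we do not claim it as new. Conditions \eqref{lin} and \eqref{half} hold, in particular, for every indeterminate moment problem. However, the Hamiltonian constructed in Theorem~\ref{T2} need not be a Hamburger Hamiltonian. That subclass obeys further restrictions, such as $n(r)=\mathrm o(r)$, and we do not characterise its spectra.
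\end{remark}

\section{Eigenvalues and the level sets of $Q$}\label{S2}

Replacing $h_3$ by $-h_3$ reflects the spectrum and turns $Q$ into $-Q$. It is therefore enough to treat the sign $+$.

\subsection{A method of estimating eigenvalues from above}

For $z=r>0$ write a real solution of \eqref{sys} as $y=|y|(-\sin\vartheta,\cos\vartheta)^\top$. Then
\begin{equation}\label{pru}
\vartheta'=r\big(h_1\sin^2\vartheta-2h_3\sin\vartheta\cos\vartheta+h_2\cos^2\vartheta\big)\ge0 .
\end{equation}
Let $\vartheta(t;r)$ be the solution with $\vartheta(0;r)=0$. It is nondecreasing in $t$ and in $r$. We use the oscillation theorem \cite[Section~2]{RS20a} in the form
\begin{equation}\label{osc}
\lambda_n^+=\inf\{r>0:\vartheta(t;r)\ge n\pi\text{ for some }t<\infty\}.
\end{equation}
If $H$ does not end with a half-line on which it is a constant projection, this follows from the formula $n_+(r)=\lim_{t\to\infty}\lfloor\vartheta(t;r)/\pi\rfloor$ proved there. Otherwise it is the usual description of the eigenvalues on a bounded interval. For example, if $L<\infty$, the angle reaches $n\pi$ at a finite time exactly when $\vartheta(L;r)>(n-\frac12)\pi$.

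As long as $0<\vartheta<\pi$, the function $w:=\cot\vartheta$ solves
\begin{equation}\label{ric}
w'=-r\big(h_1-2h_3w+h_2w^2\big)=-r\big(h_2(Q-w)^2+\upsilon\big).
\end{equation}
We call a bounded interval $I$ \emph{disconjugate at $r$} if the solution of \eqref{pru} that vanishes at $\inf I$ stays below $\pi$ on $\overline I$. In Lemma~\ref{L1} and Proposition~\ref{P1} we only need that $H\ge0$ is integrable on $I$, and not that $\tr H=1$.

\begin{lemma}\label{L1}
Each of the following statements implies the next.
\begin{enumerate}[label={\rm(\roman*)}]
\item $I$ is disconjugate at $r$.
\item For all real $g\in L^2(I,\sigma)$ with $\int_Ig\DD\sigma=0$, the function $u(t):=\int_{\inf I}^tg\DD\sigma$ satisfies
\begin{equation}\label{form}
r\int_I\upsilon u^2\DD t-2\int_IQug\DD\sigma\le\frac1r\int_Ig^2\DD\sigma .
\end{equation}
\item $B_+(I)\le15/r$.
\end{enumerate}
\end{lemma}

\begin{proof}
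Assume (i). A solution of \eqref{pru} with small positive initial value stays in $(0,\pi)$, so \eqref{ric} has a solution $w$ on $\overline I$. From $\int_I(wu^2)'=0$ we see that the left-hand side of \eqref{form} equals
\[
\int_I\big(2(w-Q)ug-r(w-Q)^2u^2\big)\DD\sigma\le\frac1r\int_Ig^2\DD\sigma .
\]

Now assume (ii). Since $\int ug\DD\sigma=0$, we may subtract a constant from $Q$. Hence we can take $c=0$ when estimating $A_+$ and $S$.

Let $E_1$ lie to the left of $E_2$, with $\sigma(E_1)=\sigma(E_2)=\ell>0$, $Q\le0$ on $E_1$ and $Q\ge\eta$ on $E_2$. For $g=\mathbf 1_{E_1}-\mathbf 1_{E_2}$, inequality \eqref{form} gives $\eta\ell^2\le2\ell/r$. Thus $A_+(I)\le2/r$.

Suppose that the minimum in the definition of $S(I)$ equals $\eta\ell>15/r$ for some $t,t',\eta$. Choose $E_1$ to the left of $t$ and $E_3$ to the right of $t'$, both of $\sigma$-measure $\ell$, on which $|Q|\le\eta$. Choose also $\gamma\in[0,1]$ and $E_2\subseteq(t,t')\cap\{|Q|\ge8\eta\}$ with
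\[
\int_{E_2}Q^2\DD\sigma=\gamma\eta^2\ell,\qquad\int_t^{t'}\upsilon\DD s\ge(1-\gamma)\eta^2\ell .
\]
Let $g:=1$ on $E_1$ and $g:=-2Q/\eta$ on $E_2$. On $E_3$ let $g$ be the constant that makes $\int g\DD\sigma=0$, and let $g:=0$ elsewhere. Trial functions with a part proportional to the coefficient are familiar from \cite{DHKS03}.

We have $\int_{E_2}|g|\DD\sigma\le\ell/4$, hence $\frac34\ell\le u\le\frac54\ell$ on $(t,t')$. The left-hand side of \eqref{form} is therefore at least
\[
\tfrac9{16}(1-\gamma)r\eta^2\ell^3+3\gamma\eta\ell^2-\eta\ell^2-\tfrac{25}{16}\eta\ell^2\ge\tfrac7{16}\eta\ell^2 .
\]
The right-hand side is at most $(1+4+\frac{25}{16})\ell/r=\frac{105}{16}\ell/r$. This yields $\eta\ell\le15/r$, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{T1}}

The essential point is the converse of Lemma~\ref{L1}. Partitions on which a product of two increments is constant are a standard tool for strings. We use such a partition, but one of the two increments is that of the unknown solution of \eqref{ric}.

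\begin{proposition}\label{P1}
Set $\delta:=1/250\,000$. If $I$ is not disconjugate at $r$, then $B_+(I)\ge\delta/r$.
\end{proposition}

\begin{proof}
Passing from $H$ to $rH$ multiplies $B_+$ by $r$, so we may assume $r=1$. There is an interval $(a,b)\subseteq I$ on which a solution $w$ of \eqref{ric} decreases from $+\infty$ to $-\infty$. Write $e:=Q-w$.

\Step{1: The partition}
Since $\upsilon$ is integrable and $w$ is unbounded at both ends, $\sigma(a,t)$ and $\sigma(t,b)$ are positive for all $t\in(a,b)$. Starting from any point and proceeding in both directions, we find consecutive cells $I_k=(t_k,t_{k+1})$, $k\in\mathbb Z$, such that
\begin{equation}\label{cell}
\eta_k:=w(t_k)-w(t_{k+1})=\int_{I_k}\big(h_2e^2+\upsilon\big)\DD t
\quad\text{satisfies}\quad\eta_k\,\sigma(I_k)=\frac1{36}.
\end{equation}
By continuity, the points $t_k$ cannot accumulate inside $(a,b)$. So they tend to $a$ and $b$, and $\eta_k\to\infty$ as $k\to\pm\infty$. We call $I_k$
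\begin{align*}
\text{\emph{low}}\quad&\text{if }\ \sigma\{s\in I_k:e(s)\le-3\eta_k\}\ge\delta/\eta_k,\\
\text{\emph{high}}\quad&\text{if }\ \sigma\{s\in I_k:e(s)\ge3\eta_k\}\ge\delta/\eta_k .
\end{align*}

\Step{2: Cells near $a$ are low, and cells near $b$ are high}
As $k\to-\infty$, the triangle inequality in $L^2(H)$, applied to $(1,-w)^\top$, gives
\[
\sqrt{\eta_k}\le\Big(\int_{I_k}h_1\Big)^{1/2}+w(t_k)\sqrt{\sigma(I_k)}=\mathrm o(1)+\frac{w(t_k)}{6\sqrt{\eta_k}} .
\]
Hence eventually $w(t_k)\ge5\eta_k$, and so $w\ge4\eta_k$ on $I_k$. Moreover, eventually
\[
\sigma\{s\in I_k:|Q(s)|>\eta_k\}\le\eta_k^{-2}\int_{I_k}h_1\le\tfrac12\sigma(I_k).
\]
Thus $e\le-3\eta_k$ on a subset of $I_k$ of $\sigma$-measure at least $1/(72\eta_k)$. The argument at $b$ is symmetric.

Consequently there are $i<j$ such that $I_i$ is low, $I_j$ is high, and the cells strictly between them are neither low nor high. We distinguish two cases.

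\Step{3: Some $k$ with $i<k<j$ satisfies $\eta_{k-1},\eta_{k+1}\le2\eta_k$}
We show that $S(I)$ is large. Set $c:=w(t_k)$ and $\eta:=21\eta_k$.

For $l=k\pm1$, Chebyshev's inequality and \eqref{cell} give
\[
\sigma\{s\in I_l:|e(s)|>9\eta_l\}\le\frac1{81\eta_l}\le\frac12\sigma(I_l).
\]
Also $|w-c|\le3\eta_k$ on $I_l$. So $|Q-c|\le\eta$ on a subset of $I_l$ of $\sigma$-measure at least $1/(144\eta_k)$.

Now consider the integral in \eqref{cell} for the cell $I_k$. The term $h_2e^2$ contributes at most $\eta_k/4$ on $\{|e|<3\eta_k\}$. Since $I_k$ is neither low nor high, it contributes at most $2\cdot170^2\delta\eta_k\le\eta_k/4$ on $\{3\eta_k\le|e|\le170\eta_k\}$. Where $|e|>170\eta_k$, we have $|Q-c|\ge8\eta$ and $(Q-c)^2\ge e^2/2$. Therefore
\[
\int_{I_k}\Big(\upsilon+h_2(Q-c)^2\mathbf 1_{\{|Q-c|\ge8\eta\}}\Big)\DD s\ge\frac{\eta_k}4 .
\]
It follows that $S(I)\ge\min\{\frac{21}{144},\frac1{84}\}>\delta$.

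\Step{4: Every $k$ with $i<k<j$ has a neighbour $l$ with $\eta_l>2\eta_k$}
Start at $k$ and move repeatedly to such a neighbour. The walk cannot turn back, so it ends at $i$ or at $j$. Hence $\eta_k\le2^{i-k}\eta_i+2^{k-j}\eta_j$, and
\[
w(t_i)-w(t_{j+1})=\sum_{k=i}^j\eta_k\le2(\eta_i+\eta_j).
\]
Set $c:=w(t_i)-3\eta_i$ and $\eta:=\eta_i+\eta_j$. Since $I_i$ is low, $Q\le c$ on a subset of $I_i$ of $\sigma$-measure at least $\delta/\eta$. Since $I_j$ is high, $Q\ge w(t_{j+1})+3\eta_j\ge c+\eta$ on a subset of $I_j$ of $\sigma$-measure at least $\delta/\eta$. Thus $A_+(I)\ge\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
Let $\Lambda_n^+>15/r$. By Lemma~\ref{L1} there are $n$ disjoint bounded intervals, none of which is disconjugate at $r$. Solutions of \eqref{pru} do not cross, and the equation is $\pi$-periodic in $\vartheta$. So $\vartheta(\cdot\,;r)\ge j\pi$ at the right end of the $j$-th interval. By \eqref{osc}, $\lambda_n^+\le r$.

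Conversely, let $r>\lambda_n^+$. Then the $n$ intervals on which $(j-1)\pi<\vartheta(\cdot\,;r)<j\pi$, $j=1,\dots,n$, are bounded and not disconjugate at $r$. Proposition~\ref{P1} gives $\Lambda_n^+\ge\delta/r$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C1}]
Both $C$ and $B_+(I)$ are the suprema of the corresponding quantities for compact subintervals. On such a subinterval take $H:=p^{-1}(Q,1)^\top(Q,1)$. With $g=pu'$, statement (ii) of Lemma~\ref{L1} says that $C\le1/r$. It implies $B_+\le15/r$, and by Proposition~\ref{P1} it holds whenever $B_+<\delta/r$.
\end{proof}

\subsection{Hamburger Hamiltonians with monotone angles}

The lower bound of \cite[Theorem~1.1]{Rei25} gives the correct order when that order is larger than one half. The next example shows what the bound measures for smaller orders.

\begin{example}
Let $l_j\asymp j^{-\delta_l}$ and $0<\phi_{j+1}-\phi_j\asymp j^{-\delta_\phi}$, where $\delta_l>1$ and $0<\delta_\phi<1$. We claim that
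\[
\lambda_n^+\asymp n^\gamma,\qquad\gamma:=\frac{\delta_l-\delta_\phi}{1-\delta_\phi}.
\]
For large $k$, the two sets on which the angle lies in $k\pi+[-\frac\pi2,-\frac\pi4]$ and in $k\pi+[\frac\pi8,\frac\pi4]$ have $\sigma$-measure $\asymp k^{-\gamma}$. We have $Q\le0$ on the first and $Q\ge1$ on the second. Hence $\Lambda_n^+\gtrsim n^{-\gamma}$.

For the converse, let $t_k$ be the first point at which the angle is at least $k\pi$. Since $\cot$ decreases between its poles, an interval with $B_+>0$ contains some $t_k$ in its interior. Among $3n$ disjoint intervals of this kind, with $n$ large, at least $n$ lie in $[t_n,L]$. As $L-t_n\asymp n^{1-\gamma}$, one of them has length $\lesssim n^{-\gamma}$. Finally, $\vartheta'\le r$ and Lemma~\ref{L1} give $B_+(I)\le5|I|$. So $\Lambda_{3n}^+\lesssim n^{-\gamma}$, and the claim follows from Theorem~\ref{T1}.

Thus the exponent $1/\gamma$ from \cite{Rei25} always equals $\rho_+$. If $\delta_l+\delta_\phi>2$, the order is $1/(\delta_l+\delta_\phi)>1/\gamma$ by \cite[Theorem~5.3]{PRW23}, and it is produced by the negative eigenvalues alone. Varying $\delta_l$ and $\delta_\phi$, we obtain indeterminate moment problems with any exponents $0<\rho_+<\rho_-<\frac12$.
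\end{example}

\section{Spectra in limit circle case}\label{S3}

\subsection{Growth of comb functions}

We call a nonconstant real entire function $F$ \emph{admissible} if $F(0)=1$ and $F^{-1}([-1,1])\subseteq\R$. We use the representation $F=\cos\theta$ of Marchenko and Ostrovskii \cite{MO75}, obtained by lifting $F$ through the covering $\cos:\C^+\to\C\setminus[-1,1]$. It has the following properties.
\begin{itemize}
\item[$\rhd$] The function $\theta$ maps $\C^+$ analytically into $\C^+$ and is continuous up to $\R$. We have $\theta(0)=0$, and $\RE\theta$ is nondecreasing on $\R$.
\item[$\rhd$] For $x\in\R$, the value $\theta(x)$ is real if and only if $|F(x)|\le1$. Otherwise $\RE\theta(x)\in\pi\mathbb Z$.
\item[$\rhd$] The zeros of $F$ are simple. They are the points at which $\theta\in\pi(\mathbb Z+\frac12)$.
\end{itemize}
For $r>0$ set
\[
\nu_\pm(r):=\frac1\pi|\RE\theta(\pm r)|,\qquad\nu:=\nu_++\nu_-,\qquad M(r):=|\theta(ir)| .
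\]

\begin{lemma}\label{L2}
For $0<a\le r$ and either sign, the following statements hold with universal constants.
\begin{enumerate}[label={\rm(\roman*)}]
\item $M(r)$ is nondecreasing, $M(r)/r$ is nonincreasing, $\IM\theta(ir)\ge M(r)/\sqrt2$, and $\nu(r)\le c_1M(r)$.
\item $\displaystyle M(r)\asymp M(a)+\int_a^r\frac{\nu(t)}t\DD t$.
\item $\displaystyle\frac{M(r)}{\sqrt r}\lesssim\frac{M(a)}{\sqrt a}+\int_a^r\frac{\nu_\pm(t)}{t^{3/2}}\DD t$, and $\asymp$ holds if $\theta$ is real on $\mp(a,r)$.
\item If $\theta$ is real on both $(a,r)$ and $-(a,r)$, then $M(r)\asymp\frac raM(a)$.
\item If $\theta$ is real on $\pm(r/2,r)$, then $\nu_\pm(r)\gtrsim M(r)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For almost all $t>0$ write $\arg\theta(\pm t)=\frac\pi2\mp\alpha_\pm(t)$. Then
\[
0\le\alpha_\pm\le\frac\pi2,\qquad\sin\alpha_\pm(t)=\frac{\pi\nu_\pm(t)}{|\theta(\pm t)|},
\]
and $\alpha_\pm(t)=\frac\pi2$ where $\theta(\pm t)$ is real. The Herglotz representation of $\log\theta$ gives
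\[
\log\frac{M(r)}{M(a)}=\frac1\pi\int_0^\infty\Big(\frac t{t^2+a^2}-\frac t{t^2+r^2}\Big)\big(\alpha_+(t)+\alpha_-(t)\big)\DD t .
\]
The kernel is nonnegative and has integral $\log(r/a)$. This proves the two monotonicity statements. The $L^1$-distance of the kernel from $t^{-1}\mathbf 1_{(a,r)}(t)$ is at most $2\log2$. Hence, for $\beta\in\{0,\frac12\}$,
\begin{equation}\label{Z}
\frac{M(r)}{r^\beta}\asymp Z_\beta(r):=\frac{M(a)}{a^\beta}\exp\int_a^r\Big(\frac{\alpha_++\alpha_-}\pi-\beta\Big)\frac{\mathrm dt}t .
\end{equation}
In particular, (iv) holds.

Let $\psi(z):=\theta(z)/\sqrt z$. Its argument is a bounded harmonic function with boundary values in $[0,\frac\pi2]$, so $\psi$ takes values in the closed first quadrant. This gives $\IM\theta(ir)\ge M(r)/\sqrt2$. It also shows that $|\psi|$ and $1/|\psi|$ are comparable to the positive harmonic functions $\RE(e^{-i\pi/4}\psi)$ and $\RE(e^{i\pi/4}/\psi)$. These dominate the Poisson integrals of their boundary values. Evaluating at $ir$, we obtain the inequalities $\lesssim$ in
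\[
\frac1r\int_r^{2r}|\theta(\pm t)|\DD t\asymp M(r),\qquad\frac1r\int_r^{2r}\frac{\mathrm dt}{|\theta(\pm t)|}\asymp\frac1{M(r)} .
\]
The reverse inequalities follow from these by the Cauchy--Schwarz inequality. The first relation implies (v). The second one implies
\begin{equation}\label{alpha}
\frac{\nu_\pm(r)}{M(r)}\lesssim\int_r^{2r}\alpha_\pm(t)\frac{\mathrm dt}t\lesssim\frac{\nu_\pm(2r)}{M(r)},
\end{equation}
and so $\nu\lesssim M$. This completes (i).

Summing \eqref{alpha} over dyadic intervals and using \eqref{Z}, we get for $r\ge4a$
\begin{equation}\label{dy}
\int_a^{r/4}\frac{\nu_\pm(t)}{t^{1+\beta}}\DD t\lesssim\int_a^rZ_\beta\alpha_\pm\frac{\mathrm dt}t,\qquad
\int_a^{r/4}Z_\beta\alpha_\pm\frac{\mathrm dt}t\lesssim\int_a^r\frac{\nu_\pm(t)}{t^{1+\beta}}\DD t .
\end{equation}
Now $\pi tZ_0'=Z_0(\alpha_++\alpha_-)$. Also $\pi tZ_{1/2}'\le Z_{1/2}\alpha_\pm$, with equality where $\alpha_\mp=\frac\pi2$. Integrating and applying \eqref{dy} yields (ii) and (iii). Here the range $(r/4,r)$ and the case $r<4a$ are covered by $M(r)\le4M(r/4)$ and $\nu\lesssim M$.
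\end{proof}

\subsection{Polynomials with approximately prescribed zeros}

To construct a spectrum, we place each zero at its prescribed position if the critical values permit it, and otherwise push it outwards as little as possible. Wherever zeros have been pushed, $\theta$ is real, and so $M$ grows at the largest rate allowed by Lemma~\ref{L2}. Conditions \eqref{lin} and \eqref{half} ensure that the zeros then catch up with their targets.

\begin{proposition}\label{P2}
Let the sequences $(\mu_j^\pm)$ be finite, let their smallest term be $1$, and assume \eqref{lin} and \eqref{half}. Then there is an admissible polynomial whose zeros are $x_j^+$ and $-x_j^-$, where
\[
\mu_j^\pm\le x_j^\pm\le C\mu_j^\pm
\]
and $C$ depends only on $K$.
\end{proposition}

\begin{proof}
Implied constants in this proof depend only on $K$.

\Step{1: Construction of the polynomial}
Put $x_1^\pm:=\mu_1^\pm$ and $x_j^\pm:=x_{j-1}^\pm+d_j^\pm$ for $j\ge2$, with parameters $d_j^\pm\in[0,D_j^\pm]$. Let
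\[
F(z):=\prod_j\Big(1-\frac z{x_j^+}\Big)\prod_j\Big(1+\frac z{x_j^-}\Big),\qquad
c_j^\pm:=\max_{\pm[x_{j-1}^\pm,\,x_j^\pm]}|F|,
\]
and consider the continuous functions
\[
f_j^\pm:=\min\{c_j^\pm-1,\ x_j^\pm-\mu_j^\pm\},\qquad j\ge2 .
\]
On the face $d_j^\pm=0$ of the parameter box we have $f_j^\pm<0$.

We choose $D_2^\pm,D_3^\pm,\dots$ successively so large that $f_j^\pm>0$ on the face $d_j^\pm=D_j^\pm$. To see that this is possible, evaluate $F$ at $\pm3x_{j-1}^\pm$. The factors belonging to earlier zeros of the same sign have modulus at least $2$. Those belonging to zeros of the opposite sign are at least $1$. The product of the remaining factors tends to $1$, uniformly on the face, as $D_j^\pm\to\infty$.

By the Poincar\'e--Miranda theorem, all $f_j^\pm$ vanish at some point of the box. Fix the corresponding $F$. Its zeros are simple, and $x_j^\pm\ge\mu_j^\pm$. Since $c_j^\pm\ge1$ and $F(0)=1$, all its critical values have modulus at least $1$. Hence $F$ is admissible, and $\nu_\pm(x_j^\pm)=j-\frac12$.

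Suppose that $t>0$ and $|F(\pm t)|>1$. If $t<x_1^\pm$, then $n_\pm(t)=0$. If $x_{j-1}^\pm<t<x_j^\pm$, then $c_j^\pm>1$, hence $x_j^\pm=\mu_j^\pm$ and $n_\pm(t)\le j-1=\nu_\pm(t)$. Beyond the last zero, $n_\pm(t)\le\nu_\pm(t)$ is clear. We conclude that
\begin{equation}\label{lag}
\nu_\pm(t)<n_\pm(t)\quad\Longrightarrow\quad\theta(\pm t)\in\R .
\end{equation}
By Lemma~\ref{L2}\,(i), this applies whenever $n_\pm(t)>c_1M(t)$.

\Step{2: Reduction to a bound for $N/M$}
Set
\[
D:=\max_{j,\pm}\frac{x_j^\pm}{\mu_j^\pm},\qquad\Gamma(t):=\frac{N(t)}{M(t)},\qquad P:=\sup_{t\ge1}\Gamma(t).
\]
Since $\nu(1)\ge\frac12$, Lemma~\ref{L2} gives $M(t)\gtrsim1+\log t$ for $t\ge1$. So $P$ is finite and $\Gamma(1)\lesssim1$.

Suppose that $D=x_j^\pm/\mu_j^\pm>2$. By \eqref{lag}, $\theta$ is real on $\pm(\mu_j^\pm,x_j^\pm)$. By \eqref{lin}, we have $j\le N(e\mu_j^\pm)\lesssim N(\mu_j^\pm)$. Parts (v) and (iii) of Lemma~\ref{L2} now give
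\[
j\ge\nu_\pm(x_j^\pm)\gtrsim M(x_j^\pm)\gtrsim\sqrt D\,M(\mu_j^\pm)\gtrsim\frac{\sqrt D}P\,j .
\]
Thus $D\lesssim1+P^2$ in any case, and it remains to bound $P$. We assume that $P$ is large in terms of $K$ and derive a contradiction.

Since $n(t/D)\le2\nu(t)$, Lemma~\ref{L2}\,(ii) shows that for $t\ge1$
\begin{equation}\label{Nup}
N(t)\le1+2\int_1^t\frac{\nu(v)}v\DD v+n(t)\log D\lesssim M(t)+n(t)\log P .
\end{equation}
Choose $b>1$ with $\Gamma(b)\ge P/2$, and let $a$ be the last point of $(1,b)$ with $\Gamma(a)=P^{3/4}$. By \eqref{Nup},
\begin{equation}\label{maj}
\max\{n_+,n_-\}>P^{2/3}M\qquad\text{on }[a,b].
\end{equation}

\Step{3: Two estimates for $\Gamma$}
Write $s:=\min\{n_+,n_-\}$ and $X(t):=M(t)/\sqrt t$. For $a\le t\le u\le b$ we claim:
\begin{enumerate}[label={\rm(\alph*)}]
\item If $s>c_1M$ on $(t,u)$, then $X(u)\asymp\sqrt{u/t}\,X(t)$ and $\Gamma(u)\lesssim\Gamma(t)$.
\item If $s\le P^{1/2}M$ on $(t,u)$, then $X(t)\lesssim X(u)$ and
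\[
\Gamma(u)\lesssim\Gamma(t)\frac{X(t)}{X(u)}+P^{1/2}.
\]
\end{enumerate}
Claim (a) follows from \eqref{lag}, Lemma~\ref{L2}\,(iv) and \eqref{lin}.

For (b), we first check that the maximum in \eqref{maj} is attained by the same sign throughout $(t,u)$. If $n_\pm(v)>P^{2/3}M(v)$, then $n_\pm>P^{1/2}M$ on $[v,2v]$. So $n_\pm$ remains the larger of the two functions on $[v,2v]\cap(t,u)$, and we can iterate.

Let the sign be $+$, say. Then $\theta$ is real on $(t,u)$, and Lemma~\ref{L2}\,(iii) gives
\begin{equation}\label{X}
X(u)\asymp X(t)+\int_t^u\frac{\nu_-(v)}{v^{3/2}}\DD v .
\end{equation}
Let $v\in(t,u)$. Either $n_-(v)\le\nu_-(2v)$, or $\theta$ is real on $-(v,2v)$ by \eqref{lag}. In the second case, Lemma~\ref{L2}\,(v) gives $\nu_-(2v)\gtrsim M(v)\ge P^{-1/2}n_-(v)$. So $n_-(v)\lesssim P^{1/2}\nu_-(2v)$ in both cases. Together with \eqref{X} and $\nu\lesssim M$, this yields
\[
\int_t^u\frac{n_-(v)}{v^{3/2}}\DD v\lesssim P^{1/2}X(u).
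\]
Inserting this into \eqref{half} and dividing by $X(u)$ proves (b).

\Step{4: The contradiction}
Note that $s$ is nondecreasing and left-continuous. Let $t_2\in[a,b]$ be minimal such that $s>c_1M$ on $(t_2,b)$. By (a) we have $\Gamma(t_2)\gtrsim P$. Hence $t_2>a$, and minimality gives $s(t_2)\le c_1M(t_2)$.

Let $t_1\in[a,t_2]$ be minimal such that $s\le P^{1/2}M$ on $(t_1,t_2)$. By (b),
\begin{equation}\label{big}
\Gamma\gtrsim P\qquad\text{on }[t_1,t_2].
\end{equation}
Hence $t_1>a$, and minimality gives $s(t_1)\ge P^{1/2}M(t_1)$.

Put $u:=P^{1/4}t_1$. Since $M(r)/r$ is nonincreasing, we have $s\ge P^{1/4}M>c_1M$ on $[t_1,u]$. In particular $u<t_2$, so both (a) and (b) apply to $(t_1,u)$. They give $X(u)\gtrsim P^{1/8}X(t_1)$ and then
\[
\Gamma(u)\lesssim P^{7/8}+P^{1/2}.
\]
For large $P$ this contradicts \eqref{big}.
\end{proof}

\subsection{Proof of Theorem~\ref{T2}}

We use three standard facts, for which we refer to \cite{dB68} and the prologue of \cite{RW25}.
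\begin{itemize}
\item[$\rhd$] Let $W$ be a real entire $2\times2$ matrix function with $W(0)=I$, $\det W=1$ and $(WJW^*-J)/(z-\bar z)\ge0$ on $\C^+$. Then $W$ is the monodromy matrix of a Hamiltonian on $(0,L)$, where $L=w_{12}'(0)-w_{21}'(0)$.
\item[$\rhd$] The set of such matrices with $L\le L_0$ is compact with respect to locally uniform convergence.
\item[$\rhd$] For two self-adjoint realisations of a system in limit circle case with $\int_0^LH>0$, the numbers of eigenvalues in any bounded interval differ by at most $2$.
\end{itemize}

\begin{proof}[Proof of {\rm(i)}$\Rightarrow${\rm(ii)}]
For finite sequences there is nothing to prove. So let $H$ have infinitely many eigenvalues, which forces $\int_0^LH>0$, and let $W$ be its monodromy matrix. First take $\mu_j^\pm=\lambda_j^\pm$.

Set $F:=\frac12\tr W$. For $\tau\in\R$, the solutions of $F(z)=\cos\tau$ are the eigenvalues of the self-adjoint realisation with $y(L)=e^{i\tau}y(0)$. Hence $F$ is admissible. For $\tau=\frac\pi2$ these eigenvalues are simple, and we obtain $|\nu_\pm-n_\pm|\le3$.

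By Lemma~\ref{L2}\,(ii), $M\asymp N$ on $[1,\infty)$. Now \eqref{lin} follows from Lemma~\ref{L2}\,(i). Inequality \eqref{half} follows from Lemma~\ref{L2}\,(iii), because $\int_a^\infty t^{-3/2}\DD t\le2N(a)/\sqrt a$.

Finally, change the terms of the sequences by factors between $1/C$ and $C$. By \eqref{lin}, this changes $N$ only by a bounded factor. If $r\ge Ca$, the new integral in \eqref{half} dominates a constant multiple of the old integral over $(a,r/C)$. If $r<Ca$, then \eqref{half} follows from \eqref{lin}. So both conditions persist.
\end{proof}

\begin{proof}[Proof of {\rm(ii)}$\Rightarrow${\rm(i)}]
If both sequences are empty, take $H=\xi_0\xi_0^\top$ on $(0,1)$. Otherwise we may rescale so that the smallest term is $1$.

\Step{1: Truncation}
For $T>1$ keep only the terms less than $T$, and let $N_T$ be the resulting function $N$. It agrees with $N$ on $(0,T]$. Since $n(T)\le N(eT)\le eKN(T)$, for $T\le a\le r$ we have
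\[
N_T(r)\le N_T(a)\Big(1+eK\log\frac ra\Big)\le6K\sqrt{\frac ra}\,N_T(a).
\]
So the truncated sequences satisfy \eqref{lin} and \eqref{half} with the constant $6K^2$. Proposition~\ref{P2} provides polynomials $F=F_T$, with a constant $C$ that is independent of $T$.

\Step{2: Completion to a monodromy matrix}
We follow Krein's construction \cite{Kre52}. With $x$ running through the zeros of $F$, let
\[
q(z):=\sum_x\frac1{|F'(x)|}\Big(\frac1{x-z}-\frac1x\Big),\qquad
W_T:=\begin{pmatrix}(1-F^2q^2)/F&Fq\\-Fq&F\end{pmatrix}.
\]
Since $Fq=\pm1$ at the zeros of $F$, the entries of $W_T$ are polynomials. Clearly $W_T(0)=I$ and $\det W_T=1$. The partial fraction expansion of $1/F$ shows that the matrix
\[
\begin{pmatrix}q&1/F\\1/F&q\end{pmatrix}
\]
has nonnegative imaginary part on $\C^+$. This is the Potapov--Ginzburg form of the inequality $(W_TJW_T^*-J)/(z-\bar z)\ge0$. Hence $W_T$ is a monodromy matrix, with length $L_T=2q'(0)$.

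The function $\tan\theta$ maps $\C^+$ into $\C^+$, and its Herglotz measure has mass $1/|F'(x)|$ at $x$. We have $|x|\ge1$, and $\IM\theta(i)\gtrsim\nu(1)\ge\frac12$ by Lemma~\ref{L2}\,(i). Therefore
\[
L_T=\sum_x\frac2{x^2|F'(x)|}\le4\IM\tan\theta(i)\le4\coth\IM\theta(i)\lesssim1,
\]
uniformly in $T$.

\Step{3: Passing to the limit}
Along some sequence $T\to\infty$, the matrices $W_T$ converge locally uniformly to the monodromy matrix $W$ of a Hamiltonian in limit circle case. We may also assume that each zero $x_j^\pm$ converges to a point of $[\mu_j^\pm,C\mu_j^\pm]$. The sequences $(\mu_j^\pm)$ have no finite accumulation point. By Hurwitz's theorem, these limits, taken with their signs, are therefore exactly the zeros of $w_{22}$, counted with multiplicity. The zeros of $w_{22}$ are simple and form the spectrum, which proves (i).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C2}]
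Taking $a=1$ in \eqref{lin} and \eqref{half}, we see that $\max\{\rho_+,\rho_-\}$ is at most $1$, and at most $\max\{\frac12,\rho_\pm\}$ for either sign. Conversely, for a pair as in (i), the sequences $\mu_j^\pm:=j^{1/\rho_\pm}$ satisfy \eqref{lin} and \eqref{half}. Here we take $\mu_j^\pm:=2^j$ if $\rho_\pm=0$.

In the situation of (ii), Karamata's theorem gives $N\asymp g$. For $\kappa>1$ and large $r$, inequality \eqref{half} with $a=r/\kappa$ yields
\[
g(r)\lesssim\sqrt\kappa\,g(r/\kappa)+\sqrt\kappa\,n_\pm(r),
\]
with a constant independent of $\kappa$. Since the index of $g$ exceeds $\frac12$, the first term on the right can be absorbed when $\kappa$ is large.
\end{proof}

\end{document}
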